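\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{remark}[thm]{Remark}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\df}[1]{{\bf #1}}
\numberwithin{equation}{section}

\begin{document}

\title[Algebras, membership games and communication]{Algebras, Membership Games and Entanglement in Number-on-the-Forehead Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach an algebra to the game of testing membership in a subgroup of a direct product. Its representations give entangled protocols and, for a class of $2$-groups, a rank computed from its relations determines the cost of protocols without entanglement. For every $k\ge4$ this yields total Boolean functions of $k$ inputs of $N$ bits that entangled players compute in the number-on-the-forehead model by announcing two bits each, while unentangled players need $\Omega(N/5^k)$ bits or qubits, however much they interact. In particular, discrepancy is not a lower bound for number-on-the-forehead communication with entanglement.
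\end{abstract}

\maketitle

\section{Introduction}

Given a Boolean function $F(x_1,\dots,x_k)$, the {\it number-on-the-forehead} game of \cite{CFL} asks $k$ players to evaluate $F$ when player $i$ sees every input except $x_i$. Let $R(F)$ be the number of bits that they must communicate to succeed with bounded error. Allowing quantum messages gives a second parameter $Q(F)$. Keeping the messages classical but allowing a shared entangled state gives a third, $R^*(F)$. Because the views of the players overlap so heavily, few lower bound techniques apply to this game. The principal one is the discrepancy method of \cite{BNS}.

For two players, Grothendieck's inequality implies that discrepancy bounds all three parameters, and that $R(F)\le2^{O(R^*(F))}$, see \cite{SZ}. For more players, Lee, Schechtman and Shraibman \cite{LSS} proved that discrepancy bounds $Q(F)$, and asked what happens in the presence of entanglement. Bri\"et, Buhrman, Lee and Vidick \cite{BBLV} extended the bound to players who share GHZ states and EPR pairs. This left open the case of general states, and with it the question of how much entanglement can save in this model.

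It is known from \cite{PWPVJ} and \cite{BV} that the entangled bias of a three-player XOR game can exceed the classical bias by any factor. In those examples both biases tend to zero, so they do not give protocols of bounded cost. Indeed, \cite{BBBLL} records that an unbounded separation was not known even in the {\it number-in-hand} model, where each player sees only one input and lower bounds are easier.

Exponential separations are known when interaction is restricted. For simultaneous number-on-the-forehead protocols with quantum messages, see \cite{GP} and \cite{YZ}. The advantage of entanglement over quantum messages is shown in \cite{CBW} for simultaneous number-in-hand protocols, and in \cite{AKLN} for two-party one-way protocols computing a total function.

\subsection{A separation of the largest possible size}
We show that for each fixed $k\ge4$ there are total functions on inputs of length $N$ with
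\[ R^*(F)\le 2k \qquad\text{and}\qquad R(F),\,Q(F)=\Omega(N). \]
The entangled protocol consists of a single simultaneous round. The lower bound allows unlimited interaction, and it holds even for protocols that are only required to beat a coin toss by an exponentially small amount. It is a discrepancy bound, so the theorems of \cite{LSS} and \cite{BBLV} do not extend to general entangled states. Quantum messages alone can never save more than an exponential amount, so no gap of this size can exist between $Q$ and $R$. The precise statement is Theorem \ref{thm:main}. We do not settle the case $k=3$.

Our approach resembles that of Helton, Meyer, Paulsen and Satriano \cite{HMPS}. They encode the rules of a synchronous game as the relations of an algebra, so that perfect quantum strategies become representations and perfect classical strategies become characters. A multiplayer version, based on subgroups of direct products, appears in \cite{BH}. We choose the relations first and read the game off from them. For a communication bound it is not enough that the algebra has no characters. We need a numerical measure of how far it is from having one, which we call the {\it defect}, and we need this number to control players who see almost all of the input.

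\subsection{Outline of paper}
In Section \ref{sec:def}, we fix the models of communication.

In Section \ref{sec:alg}, we introduce membership games, their algebras and the defect.

In Section \ref{sec:char}, we show that the defect controls all classical strategies, and not only those given by characters.

In Section \ref{sec:defect}, we construct relations whose defect is as large as possible, up to a constant factor.

In Section \ref{sec:lift}, we prove a general theorem that transfers discrepancy bounds to the number-on-the-forehead model.

In Section \ref{sec:main}, we combine these results.

\section{Protocols and Cylinders}\label{sec:def}

Throughout, $\E$ denotes a uniform average, logarithms are to base $2$, and $e(t)=e^{2\pi \sqrt{-1}\,t}$. A complex-valued function is called \df{bounded} if its modulus is at most $1$.

\subsection{Definitions of protocols}
Let $X$ be a finite set and let $F:X^k\to\{0,1\}$. For $x\in X^k$, player $i$ sees $x_{-i}=(x_j)_{j\ne i}$. All players also see a common random string.

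In a \df{classical protocol} the players write bits on a blackboard, and the cost is the largest number of bits written. In an \df{entangled protocol} they may in addition measure their parts of a finite dimensional state that does not depend on $x$. In a \df{quantum protocol} they start in a product state. At each step, following a fixed schedule, one player applies a unitary that depends on that player's view and passes one qubit to another player. A designated player makes a final measurement, and the cost is the number of qubits passed. We call classical and quantum protocols \df{unassisted}.

A protocol has \df{advantage} $\epsilon$ if on every input $x$ it outputs $F(x)$ with probability at least $\frac12+\epsilon$. The least costs of classical, entangled and quantum protocols with advantage $\frac16$ are $R(F)$, $R^*(F)$ and $Q(F)$, respectively.

\subsection{A property of unassisted protocols}
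A \df{cylinder product} in a set of variables $(x_j)_{j\in J}$ is a function $\prod_{j\in J}\phi_j$, where $\phi_j$ is bounded and does not depend on $x_j$. The following is standard, see \cite{Kr} and \cite{LSS}.

\begin{prop}\label{prop:cyl}
The acceptance probability of an unassisted protocol of cost $t$ is a convex combination of sums of at most $4^t$ cylinder products.
\end{prop}
\begin{proof}
Fix the random string. In the classical case, the probability of each of the at most $2^t$ transcripts is a cylinder product. In the quantum case, expand each qubit in the standard basis at the moment it is passed. The final state becomes $\sum_{m\in\{0,1\}^t}\bigotimes_i\psi_{i,m}(x_{-i})$ with $\|\psi_{i,m}\|\le1$. The acceptance probability is $\sum_{m,m'}\prod_i\langle\Pi_i\psi_{i,m},\psi_{i,m'}\rangle$, where $\Pi_i$ is the accepting projection for the designated player and the identity for the others.
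\end{proof}

Since the players can announce approximations to all of these factors, $R(F)\le2^{O(Q(F))}$ for fixed $k$.

\section{The *-algebra of a membership game}\label{sec:alg}

\subsection{Subgroups and left ideals}
Let $G_1,\dots,G_k$ be finite groups and let $H$ be a subgroup of $G=G_1\times\dots\times G_k$. In the \df{membership game} of $H$, player $i$ receives $g_i\in G_i$ and answers with a sign. A strategy is \df{perfect} if the product of the answers has expectation $1_H(g)$ for every $g=(g_1,\dots,g_k)$. The rules of the game generate the left ideal
\[ \cl I(H)=\sum_{h\in H}\bb C[G](h-1) \]
in $\bb C[G]=\bb C[G_1]\otimes\dots\otimes\bb C[G_k]$. This ideal is always proper, and the representation on the quotient provides a strategy. The state below is the subgroup state used by Watrous \cite{Wa}.

\begin{prop}\label{prop:perfect}
Every membership game has a perfect entangled strategy. Consequently, entangled players can decide whether $g\in H$ with error at most $\frac14$ by simultaneously announcing two bits each.
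\end{prop}
\begin{proof}
Regard $G$ as an orthonormal basis of $\bb C[G]$ and let $\psi=|H|^{-1/2}\sum_{h\in H}h$. This vector is annihilated by $\cl I(H)$, and $\langle g\psi,\psi\rangle=1_H(g)$. The players share $2^{-1/2}(|0\cdots0\rangle+|1\cdots1\rangle)\otimes\psi$, and player $i$ measures the self-adjoint unitary
\[ |1\rangle\langle0|\otimes g_i+|0\rangle\langle1|\otimes g_i^{-1}. \]
The product of the outcomes has expectation $\operatorname{Re}\langle g\psi,\psi\rangle=1_H(g)$. For the second statement, play twice and accept if both products are $1$.
\end{proof}

\subsection{Generators, relations and characters}
Let $V$ be a finite abelian group with $32V=0$. A \df{form} on $V$ is a bi-additive map $\beta:V\times V\to\bb R/\bb Z$. Its \df{rank} is
\[ \rk\beta=\log\big|\{\beta(u,\cdot):u\in V\}\big|. \]
Rank is subadditive, and it does not increase when either variable is composed with a homomorphism. On $\bb F_2^n$ it is the usual matrix rank. For a homomorphism $L$ into $V$ we write $\beta\circ L$ for $\beta(L\,\cdot,L\,\cdot)$.

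A \df{quadratic phase} with form $\sigma$ is a function $P$ of modulus one such that
\[ P(u+v)P(0)=P(u)P(v)e(\sigma(u,v)). \]
The form $\sigma$ is then symmetric, and forms add when phases are multiplied. Put $\Delta_hf(u)=f(u+h)\overline{f(u)}$. Since $\Delta_hP$ is a constant multiple of $e(\sigma(h,\cdot))$, we have $\Delta_{h_1}\Delta_{h_2}\Delta_{h_3}P=1$ and
\begin{equation}\label{eq:gauss}
|\E P|^2=\E_h\E_u\Delta_hP(u)\le2^{-\rk\sigma}.
\end{equation}

Given a form $\beta$, let $\cl A(V,\beta)$ be the *-algebra with unitary generators $U_u$, $u\in V$, and relations
\[ U_uU_v=e(\beta(u,v))U_{u+v}. \]
It acts on $\ell^2(V)$ by $U_u\delta_v=e(\beta(u,v))\delta_{u+v}$, so the $U_u$ are a basis and $\cl A(V,\beta)$ is a finite dimensional C*-algebra. Let $\mu$ be the group of $64$th roots of unity. The unitaries $zU_u$ with $z\in\mu$ form a group $G(V,\beta)$ of order $64|V|$.

\begin{prop}\label{prop:char}
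The algebra $\cl A(V,\beta)$ has a character if and only if $\beta$ is symmetric. The values of a character on the generators form a $\mu$-valued quadratic phase with form $-\beta$.
\end{prop}
\begin{proof}
We have $U_uU_v=e(\beta(u,v)-\beta(v,u))U_vU_u$. A character forces these scalars to be $1$. Conversely, if they are all $1$, then the algebra is commutative and has a character. The last assertion follows from the relations and from $U_u^{64}=e\big(\binom{64}{2}\beta(u,u)\big)=1$.
\end{proof}

\subsection{Systems and their defect}
Let $W$ be a finite abelian group with $32W=0$, and let $\Lambda$ be an automorphism of $W$ such that $\Lambda-1$ is also an automorphism. Put $S=W\times W$ and define $L_1,\dots,L_4:S\to W$ by
\[ L_1(u,v)=u,\quad L_2(u,v)=v,\quad L_3(u,v)=u+v,\quad L_4(u,v)=u+\Lambda v. \]
For $i\ne j$, the map $L_i$ restricts to a bijection from $\ker L_j$ onto $W$.

\begin{defn}
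A \df{system} consists of $W$, $\Lambda$ and forms $\beta_1,\dots,\beta_4$ on $W$ such that $B=\sum_i\beta_i\circ L_i$ is symmetric. Its \df{defect} is
\[ \rho=\min\Big\{\rk\Big(B-\sum_i\sigma_i\circ L_i\Big):\ \sigma_1,\dots,\sigma_4\text{ symmetric forms on }W\Big\}. \]
\end{defn}

Thus the joint algebra $\cl A(S,B)$ is commutative, although the algebras $\cl A(W,\beta_i)$ of the individual players need not be. The defect measures how much the joint relations must change if each player's algebra is to have a character.

Given a system, let $G_i=G(W,\beta_i)$ and consider the subgroup
\[ \widetilde H=\{(z_iU_{L_is})_{i=1}^4: s\in S,\ z_i\in\mu\}\subseteq G_1\times G_2\times G_3\times G_4, \]
which has index $|W|^2$. Fix a character $U_s\mapsto T(s)$ of $\cl A(S,B)$. Then
\[ \theta\big((z_iU_{L_is})_i\big)=z_1z_2z_3z_4\,T(s) \]
is a homomorphism from $\widetilde H$ onto $\mu$. The \df{subgroup of the system} is $H=\ker\theta$.

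\begin{prop}\label{prop:upper}
Four classical players holding $g_1,\dots,g_4$ can decide whether $g\in H$ with error at most $\frac14$, using $2\rho+O(1)$ bits.
\end{prop}
\begin{proof}
Write $g_i=z_iU_{u_i}$. The players test whether $g\in\widetilde H$ by evaluating at $(u_i)$ two random characters of $W^4$ that are trivial on the image of $S$. This takes $O(1)$ bits. Suppose then that $u_i=L_is$, where $s=(u_1,u_2)$.

Let the $\sigma_i$ attain the defect. By Proposition \ref{prop:char} there are $\mu$-valued quadratic phases $P_i$ with form $\sigma_i$ and $P_i(0)=1$. The form of $P=T\prod_iP_i\circ L_i$ has a kernel $S_0$ of index $2^\rho$. The restriction of $P$ to $S_0$ is a character, which extends to a character $\chi$ of $S$, and $P\overline\chi$ is constant on cosets of $S_0$. Players 1 and 2 announce the cosets of $(u_1,0)$ and $(0,u_2)$ and the values of $\chi$ at these points. This determines $P(s)$. Each player also announces $z_i\overline{P_i(u_i)}$, and the product of these four numbers with $P(s)$ is $\theta(g)$.
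\end{proof}

\section{Bounded Functions versus Characters}\label{sec:char}

The protocol just given uses only characters of commutative algebras. This section shows that arbitrary functions cannot do much better. We prove:

\begin{thm}\label{thm:corr}
There is an absolute constant $0<c\le1$ such that for every system of defect $\rho$, every odd integer $d$ and all bounded functions $f_1,\dots,f_4$ on $W$,
\[ \Big|\E_{s\in S}\,T(s)^d\prod_{i=1}^4f_i(L_is)\Big|\le2^{1-c\rho}. \]
\end{thm}

We use two results from additive combinatorics. In both, $A$ is a finite nonempty subset of an abelian group, $\kappa\ge2$, and the implied constants are absolute.
\begin{itemize}
\item (Balog--Szemer\'edi--Gowers, see \cite[Section 2.5]{TV}.) If $a_1+a_2=a_3+a_4$ has at least $|A|^3/\kappa$ solutions in $A$, then some $A'\subseteq A$ satisfies $|A'|\ge\kappa^{-O(1)}|A|$ and $|A'+A'|\le\kappa^{O(1)}|A'|$.
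\item (Gowers--Green--Manners--Tao \cite[Theorem 1.1]{GGMT}.) If the group is annihilated by $32$ and $|A+A|\le\kappa|A|$, then $A$ is covered by $\kappa^{O(1)}$ cosets of a subgroup of size at most $|A|$.
\end{itemize}

Recall that $\|f\|_{U^3}^8=\E_{u,h_1,h_2,h_3}\Delta_{h_1}\Delta_{h_2}\Delta_{h_3}f(u)$. The inverse theorem for this norm goes back to \cite{GT} and \cite{Sa}. We need it with polynomial bounds for groups of exponent $32$, so we include a proof. It adapts the argument used for testing stabilizer states in \cite{GNW}, \cite{ABD} and \cite{BDH}.

\begin{lemma}\label{lem:inverse}
There is an absolute constant $C_0\ge1$ with the following property. If $V$ is a finite abelian group with $32V=0$, $0<\delta\le\frac12$, and $f$ is a bounded function on $V$ with $\|f\|_{U^3}\ge\delta$, then $|\E f\overline P|\ge\delta^{C_0}$ for some quadratic phase $P$ on $V$.
\end{lemma}
\begin{proof}
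Let $\nu=|V|$, $\langle f,g\rangle=\E f\overline g$ and $\widehat V=\operatorname{Hom}(V,\bb R/\bb Z)$. For $z=(h,\xi)$ in $V\times\widehat V$ put $(Y_zf)(u)=e(\xi(u))f(u+h)$. Then $Y_zY_w$ is a scalar multiple of $Y_{z+w}$, and $Y_zY_w=e([z,w])Y_wY_z$, where $[(h,\xi),(h',\xi')]=\xi'(h)-\xi(h')$. Set $p(z)=|\langle Y_zf,f\rangle|^2$ and $p(A)=\sum_{z\in A}p(z)$. Then $p$ is even, $0\le p\le1$, and Parseval's identity gives
\[ \sum_zp(z)\le\nu,\qquad\sum_zp(z)^2=\nu\|f\|_{U^3}^8. \]
Let $\Pi$ be the operator $g\mapsto\langle g,f\rangle f$. Expanding $p(z)=\Tr(\Pi Y_z\Pi Y_z^*)$ in the orthonormal basis $\nu^{-1/2}Y_w$ of the space of operators gives
\begin{equation}\label{eq:selfdual}
p(z)=\nu^{-1}\sum_wp(w)e([z,w]).
\end{equation}
Summing \eqref{eq:selfdual} over a coset of a subgroup $K$ shows that
\begin{equation}\label{eq:coset}
p(z+K)\le p(K).
\end{equation}

We first find a subgroup on which $p$ is large. By \eqref{eq:selfdual} and the Cauchy--Schwarz inequality,
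\[ \sum_{z,w}p(z)p(w)p(z+w)=\nu\sum_zp(z)^3\ge\delta^{16}\nu^2. \]
Let $A=\{z:p(z)\ge\delta^{16}/6\}$. The terms in which one of $z,w,z+w$ lies outside $A$ contribute at most $\delta^{16}\nu^2/2$. Hence at least $\delta^{16}\nu^2/2$ pairs in $A$ have their sum in $A$, and $\delta^9\nu\le|A|\le6\delta^{-16}\nu$. By Cauchy--Schwarz, $A$ has at least $\delta^{O(1)}|A|^3$ additive quadruples. The two quoted results and \eqref{eq:coset} now give a subgroup $K$ with
\[ |K|\le\delta^{-O(1)}\nu,\qquad p(K)\ge\delta^{O(1)}\nu. \]

Next we make the operators commute. Call a subgroup isotropic if $[\cdot,\cdot]$ vanishes on it, and let $I$ be maximal among the isotropic subgroups of $K$. The operator $Z=\E_{z\in K}Y_z\Pi Y_z^*$ is positive, has trace at most $1$, and commutes with $Y_z$ for $z\in K$. Its top eigenspace therefore contains a joint eigenvector $g$ of the $Y_w$, $w\in I$, together with all $Y_zg$, $z\in K$. By maximality, different cosets $z+I$ give different joint eigenvalues. So this eigenspace has dimension at least $[K:I]$, and
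\[ p(K)/|K|=\Tr(\Pi Z)\le\|Z\|\le[K:I]^{-1}. \]
Thus $[K:I]\le\delta^{-O(1)}$, and \eqref{eq:coset} gives $p(I)\ge\delta^{O(1)}\nu$.

Extend $I$ to a maximal isotropic subgroup $J$ of $V\times\widehat V$. Then $J$ is its own annihilator and $|J|=\nu$. Applying one $Y_z$ from each coset of $J$ to a unit joint eigenvector of the $Y_w$, $w\in J$, we obtain an orthonormal basis $g_1,\dots,g_\nu$ of joint eigenvectors. Their eigenvalues are a fixed function on $J$ multiplied by the $\nu$ characters of $J$. Hence $p(J)=\nu\sum_j|\langle f,g_j\rangle|^4$, and some $g=g_j$ satisfies $|\langle f,g\rangle|\ge\delta^{O(1)}$.

Let $V_0$ be the projection of $J$ to $V$. Since $(0,\xi)\in J$ whenever $\xi$ vanishes on $V_0$, the function $g$ is supported on one coset of $V_0$. For $(h,\xi)\in J$, the function $g(u+h)$ is a unimodular constant times $e(-\xi(u))g(u)$. It follows that $|g|=[V:V_0]^{1/2}$ on its support, and that for $a$ in the support, $h\mapsto g(a+h)/|g(a)|$ is a quadratic phase on $V_0$. Also $|\langle f,g\rangle|\le[V:V_0]^{-1/2}$, so $[V:V_0]=2^b\le\delta^{-O(1)}$.

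It remains to pass from $V_0$ to $V$. Write $V=\bigoplus_{j=1}^5V_j$ with $V_j$ free over $\bb Z/2^j$. By the Smith normal form, $V_j$ has a basis all but at most $b$ of whose members lie in $V_0$. Hence $V=V'\oplus V''$ with $V'\subseteq V_0$ and $|V''|\le2^{15b}$. Some coset $a+V'$ in the support of $g$ contributes at least $\delta^{O(1)}$ in modulus to $\langle f,g\rangle$. The formula $P_0(u'+u'')=g(a+u')/|g(a)|$, where we take $a\in V''$, defines a quadratic phase on $V$ with $|\E f\overline{P_0}1_{a+V'}|\ge\delta^{O(1)}$. Finally, $1_{a+V'}(u)$ is an average of functions $e(\xi(u-a))$, and one of them can be absorbed into $P_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:corr}]
Denote the average in the statement by $\cl T(f_1,\dots,f_4)$. If a bounded function $\phi$ on $S$ is invariant under a subgroup $K$, then $|\E\,\phi\psi|^2\le\E_{h\in K}\E\,\Delta_h\psi$ for every $\psi$. Fix $i$ and apply this three times, with $K=\ker L_j$ for the three indices $j\ne i$. This removes the functions $f_j$. The third differences of $T^d$ equal $1$, and $L_i$ maps each $\ker L_j$ bijectively onto $W$. Therefore
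\begin{equation}\label{eq:gvn}
|\cl T(f_1,\dots,f_4)|\le\|f_i\|_{U^3}.
\end{equation}

We now replace the $f_i$ by quadratic phases, using the dual function device from the study of linear configurations, see \cite{Ma}. Let $\delta=\min\{|\cl T(f_1,\dots,f_4)|,\frac12\}$, which we may assume is positive. Let $D(u)$ be the average of $T(s)^d\prod_{j\ne1}f_j(L_js)$ over $L_1s=u$. Then $D$ is bounded and $\cl T(f,f_2,f_3,f_4)=\E fD$ for every $f$. By \eqref{eq:gvn},
\[ \delta^2\le\E|D|^2=\cl T(\overline D,f_2,f_3,f_4)\le\|D\|_{U^3}. \]
By Lemma \ref{lem:inverse} we may replace $f_1$ by a quadratic phase and keep $|\cl T|\ge\delta^{2C_0}$. Doing the same for $f_2,f_3,f_4$ gives quadratic phases $P_i$, with forms $\sigma_i$, such that $|\cl T(P_1,\dots,P_4)|\ge\delta^{(2C_0)^4}$.

The function being averaged is now a quadratic phase with form $-dB+\sum_i\sigma_i\circ L_i$. Since $d$ is invertible modulo $32$, this form has rank at least $\rho$. By \eqref{eq:gauss}, $\delta^{(2C_0)^4}\le2^{-\rho/2}$. As $|\cl T(f_1,\dots,f_4)|\le2\delta$, the theorem follows with $c=\frac12(2C_0)^{-4}$.
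\end{proof}

\section{Systems with large defect}\label{sec:defect}

If we could divide by $2$, then $\sigma_i(u,v)=\frac12(\beta_i(u,v)+\beta_i(v,u))$ would show that every system has defect zero. For $2$-groups this fails badly.

\begin{thm}\label{thm:defect}
For every $n\ge17$ there is a system with $|W|\le2^{50n}$ and $\rho\ge n/1600$.
\end{thm}

The relations will be built from five matrices. A matrix over $\bb F_2$ is \df{alternating} if it is symmetric and has zero diagonal.

\begin{lemma}\label{lem:matrices}
For $n\ge17$ there are alternating $\Omega_0,\dots,\Omega_4\in M_n(\bb F_2)$ such that for every $M\in M_n(\bb F_2)$, one of the matrices $\Omega_a+M\Omega_a+\Omega_aM^{\mathsf T}$ has rank greater than $n/100$.
\end{lemma}
\begin{proof}
Fix $M$, with eigenvalues $\lambda_1,\dots,\lambda_n$ in $\overline{\bb F}_2$. Putting $M$ in triangular form shows that the linear map $\Omega\mapsto\Omega+M\Omega+\Omega M^{\mathsf T}$ on alternating matrices has eigenvalues $1+\lambda_i+\lambda_j$ for $i<j$. The pairs with $\lambda_i+\lambda_j=1$ form a graph without triangles, since adding the three equations of a triangle gives $0=1$. By Mantel's theorem there are at most $n^2/4$ such pairs. So the map has rank at least $n^2/4-n/2$.

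There are at most $2^{n^2/50}$ matrices of rank at most $n/100$. Hence five independent uniformly random alternating matrices fail for some $M$ with probability at most
\[ 2^{n^2}\big(2^{n^2/50-n^2/4+n/2}\big)^5=2^{-3n^2/20+5n/2}<1.\qedhere \]
\end{proof}

\subsection{The relations}
Let $\tau$ be an indeterminate, let $p=\tau^2-\tau-1$, and put $\cl R=(\bb Z/32)[\tau]/(p^5)$. The elements $p^a$ and $\tau p^a$, $0\le a\le4$, form a basis of $\cl R$ over $\bb Z/32$. Since $\tau(\tau-1)=1+p$, both $\tau$ and $\tau-1$ are units. Let $\ell_a:\cl R\to\bb R/\bb Z$ be the additive map that sends $p^a$ to $2^{a-5}$ and the other nine basis elements to $0$.

Lift the matrices of Lemma \ref{lem:matrices} to skew-symmetric integer matrices, and define a form on $\cl R^n$ by
\[ \omega(u,v)=\sum_{a=0}^4\ell_a(u^{\mathsf T}\Omega_av). \]
For $r\in\cl R$ we have $\omega(ru,v)=\omega(u,rv)$ and $\omega(ru,u)=0$. In particular $\omega$ is antisymmetric and its kernel is an $\cl R$-submodule. Let $W$ be the quotient of $\cl R^n$ by this kernel, and let $\Lambda$ be multiplication by $\tau$. Then $|W|\le2^{50n}$.

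Put $(c_1,c_2,c_3,c_4)=(\tau-1,\ \tau-\tau^2,\ -\tau,\ 1)$ and $\omega_i(u,v)=\omega(c_iu,v)$. The identities
\[ c_1+c_3+c_4=0,\qquad c_3+\tau c_4=0,\qquad c_2+c_3+\tau^2c_4=0 \]
give $\sum_i\omega_i\circ L_i=0$. Write $W$ as a direct sum of cyclic groups with generators $w_1,w_2,\dots$, and let $\beta_i(w_j,w_l)$ be $\omega_i(w_j,w_l)$ for $j<l$ and $0$ otherwise. This defines forms with
\[ \beta_i(u,v)-\beta_i(v,u)=\omega_i(u,v). \]
Hence $B=\sum_i\beta_i\circ L_i$ is symmetric, and we have a system.

\subsection{Computing the defect}
\begin{proof}[Proof of Theorem \ref{thm:defect}]
Let the $\sigma_i$ attain the defect of the system above. Put $\gamma_i=\beta_i-\sigma_i$ and $\Gamma=\sum_i\gamma_i\circ L_i$, so that $\rk\Gamma=\rho$. Write $\gamma=\gamma_4$. Then
\begin{equation}\label{eq:anti}
\gamma(u,v)-\gamma(v,u)=\omega(u,v).
\end{equation}
For $r\in\bb Z[\tau]$ let $D_r(u,v)=\gamma(ru,v)-\gamma(u,rv)$. From the definition of the $L_i$,
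\[ D_\tau(u,v)=\Gamma\big((0,u),(v,0)\big)-\Gamma\big((u,0),(0,v)\big), \]
so $\rk D_\tau\le2\rho$. If $r$ has degree at most $8$, we can write $r(\tau)-r(\tau')=(\tau-\tau')\sum_{j=0}^7\tau^jh_j(\tau')$ with integer polynomials $h_j$. Then $D_r(u,v)=\sum_jD_\tau(\tau^ju,h_j(\tau)v)$, whence
\begin{equation}\label{eq:Dr}
\rk D_r\le16\rho.
\end{equation}

We apply this to $r_a=2^{4-a}p^a$, $0\le a\le4$. Let $x,y\in\bb Z^n$ and let $b$ be one of the ten basis elements of $\cl R$. Since $\ell_{a+j}(r_ap^j)=2^{j-1}$ for $a+j\le4$, and this is an integer unless $j=0$, we have
\begin{equation}\label{eq:socle}
\omega(r_ax,by)=\begin{cases}\frac12x^{\mathsf T}\Omega_ay& b=1,\\ 0& b\ne1.\end{cases}
\end{equation}
Consequently, for $x_0,\dots,x_4\in\bb Z^n$, the element $w=\sum_ar_ax_a$ of $W$ depends only on $\sum_a\Omega_ax_a$ modulo $2$, and $2w=0$. So $y\mapsto\gamma(w,y)$ is $\frac12$ times a linear functional on $\bb F_2^n$, and this functional depends linearly on $\sum_a\Omega_ax_a$. Thus there is a single matrix $M\in M_n(\bb F_2)$ with
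\[ \gamma(r_ax,y)=\tfrac12y^{\mathsf T}M\Omega_ax\qquad\text{for all }a,x,y. \]
Using \eqref{eq:anti} and \eqref{eq:socle} we obtain
\begin{align*}
D_{r_a}(y,x)&=\gamma(r_ay,x)-\gamma(r_ax,y)+\omega(r_ax,y)\\
&=\tfrac12x^{\mathsf T}\big(M\Omega_a+\Omega_aM^{\mathsf T}+\Omega_a\big)y.
\end{align*}
By \eqref{eq:Dr}, all five of these matrices have rank at most $16\rho$ over $\bb F_2$. Lemma \ref{lem:matrices} gives $16\rho>n/100$.
\end{proof}

\section{From Hands to Foreheads}\label{sec:lift}

So far each player has seen only one group element. We cannot simply write these elements on the foreheads, since any two of the $L_is$ determine $s$. Instead we let the element of player $i$ be a function of $x_{-i}$ that is hard to compute for anyone who lacks one of its arguments. Inner products are used in this way in \cite{KLM} to separate randomized from deterministic protocols, and a related composition is used for simultaneous protocols in \cite{YZ}. We show that this composition preserves exponentially small discrepancy.

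Let $k\ge3$, let $q\ge k^2$ be a prime power, and put
\[ r=(4k+4)2^k,\qquad X=\bb F_q^{\,r},\qquad\eta=q^{-4k-4}. \]
For $x\in X^k$ define
\[ \pi_i(x)=\sum_{l=1}^r\prod_{j\ne i}x_{j,l}\in\bb F_q,\qquad\pi=(\pi_1,\dots,\pi_k). \]
Note that $\pi_i$ depends only on $x_{-i}$.

\begin{thm}\label{thm:lift}
Let $\Phi:\bb F_q^k\to\bb C$. Assume that the average of $|\Phi|$ equals $1$ whenever one coordinate is fixed to any value, and that
\[ \Big|\E_v\,\Phi(v)\prod_if_i(v_i)\Big|\le\delta \]
for all bounded $f_1,\dots,f_k$. Then $\E_x|\Phi(\pi(x))|\ge\frac12$, and every cylinder product $\phi$ on $X^k$ satisfies
\[ |\E_x\,\Phi(\pi(x))\phi(x)|\le4(\delta+2q^{-2})^{1/2^k}. \]
\end{thm}

The only property of $\pi$ that we need is the following form of the estimate in \cite{BNS}.

\begin{lemma}\label{lem:bns}
If $\chi$ is a nontrivial additive character of $\bb F_q$ and $\phi$ is a cylinder product in the $k-1$ variables $x_{-i}$, then $|\E\,\chi(\pi_i)\phi|\le\eta$.
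\end{lemma}
\begin{proof}
Applying Cauchy--Schwarz once in each variable removes the factors of $\phi$ and replaces each $x_j$ by the difference of two independent copies. So $|\E\,\chi(\pi_i)\phi|^{2^{k-1}}\le\E\,\chi(\pi_i)$. The right side is the $r$th power of the probability that a product of $k-2$ random field elements vanishes. This probability is at most $k/q\le q^{-1/2}$, and $q^{-r/2^k}=\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lift}]
We expand $\Phi$ and $|\Phi|$ in the $q^k$ characters $\chi=(\chi_1,\dots,\chi_k)$ of $\bb F_q^k$. Since $\E|\Phi|=1$, all coefficients have modulus at most $1$, and $|\Phi|\le q^k$. If $\chi_i\ne1$, then fixing $x_i$ and applying Lemma \ref{lem:bns} gives $|\E\prod_j\chi_j(\pi_j)|\le\eta$. Hence $\E|\Phi\circ\pi|\ge1-q^k\eta\ge\frac12$.

For the second assertion we replace the $\pi_i$, one at a time, by independent variables. Let $u$ be uniform in $\bb F_q^k$ and independent of $x$. For $0\le i\le k$ let $\delta_i$ be the maximum, over bounded functions $\phi_j$, of
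\[ \Big|\E_{x,u}\,\Phi\big(u_1,\dots,u_i,\pi_{i+1}(x),\dots,\pi_k(x)\big)\prod_{j=1}^k\phi_j(x_{-j},u_j)\Big|. \]
We must bound $\delta_0$, and fixing $x$ shows that $\delta_k\le\delta$. We claim that
\begin{equation}\label{eq:hybrid}
\delta_{i-1}^2\le\delta_i+2q^{-2}\qquad(1\le i\le k).
\end{equation}

Choose $\phi_j$ attaining $\delta_{i-1}$. For $y=x_{-i}$ and $v\in\bb F_q$ put
\[ D(y,v)=\E_{x_i,u}\,\Phi\big(u_1,\dots,u_{i-1},v,\pi_{i+1}(x),\dots,\pi_k(x)\big)\prod_{j\ne i}\phi_j(x_{-j},u_j). \]
Then
\begin{equation}\label{eq:ends}
\delta_{i-1}^2\le\E_y|D(y,\pi_i(y))|^2\qquad\text{and}\qquad\E_{y,v}|D(y,v)|\le\delta_i,
\end{equation}
the latter because we may take $\phi_i$ to be the conjugate phase of $D$ in the definition of $\delta_i$.

Expanding $\Phi$ gives $D(y,v)=\sum_\chi\widehat\Phi(\chi)\chi_i(v)\zeta_\chi(y)$, where each $\zeta_\chi$ is an average of cylinder products in $y$. Each $\zeta_\chi\overline{\zeta_{\chi'}}$ is again such an average. In the expansion of $|D(y,\pi_i(y))|^2$, the terms with $\chi_i=\chi_i'$ add up to $\E_v|D(y,v)|^2$. By Lemma \ref{lem:bns}, each remaining term has mean at most $\eta$ in modulus. Hence
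\begin{equation}\label{eq:swap}
\E_y|D(y,\pi_i(y))|^2\le\E_{y,v}|D(y,v)|^2+q^{2k}\eta.
\end{equation}

To return from the second moment to the first, define $D^+$ like $D$, with $|\Phi|$ in place of $\Phi$ and with every $\phi_j=1$. Then $|D|\le D^+\le q^k$. Expand $|\Phi|$ in the definition of $D^+$. The terms with $\chi_j=1$ for all $j\ne i$ add up to $1$, by hypothesis. The terms with $\chi_j\ne1$ for some $j<i$ vanish. Every other term is at most $|\Theta(y)|$ in modulus, where
\[ \Theta(y)=\E_{x_i}\prod_{j>i}\chi_j(\pi_j(x)) \]
and $\chi_l\ne1$ for some $l>i$. Write $\E_y|\Theta(y)|^2$ as an average over $y$ and two copies $x_i,x_i'$, and fix $x_l$ and $x_i'$. The factor $\chi_l(\pi_l(x))$ is then multiplied by a cylinder product in $x_{-l}$. Indeed, the second copy of this factor does not depend on $x_i$, and for $j\ne l$ neither copy of the $j$th factor depends on $x_j$. So $\E|\Theta|^2\le\eta$ by Lemma \ref{lem:bns}. It follows that $\E|D^+-1|\le q^k\sqrt\eta$, and
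\[ \E|D|^2\le\E|D|D^+\le\E|D|+q^{2k}\sqrt\eta. \]
Together with \eqref{eq:ends}, \eqref{eq:swap} and $q^{2k}\sqrt\eta=q^{-2}$, this proves \eqref{eq:hybrid}.

Finally, let $a_i=\delta_i+2q^{-2}$. By \eqref{eq:hybrid}, $a_{i-1}\le\sqrt{a_i}+2q^{-2}\le2\sqrt{a_i}$. Therefore $\delta_0\le a_0\le4a_k^{1/2^k}$.
\end{proof}

\section{The case of 4 or more players}\label{sec:main}

We can now prove the separation.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that for all integers $k\ge4$ and $m\ge3$ there is a function $F:(\{0,1\}^N)^k\to\{0,1\}$, with $N\le C\,5^km$, that has the following properties.
\begin{enumerate}
\item Entangled players can compute $F$ with error at most $\frac14$ by simultaneously announcing two bits each.
\item Every unassisted protocol for $F$ of cost at most $m$, classical or quantum, has advantage at most $2^{-m}$.
\end{enumerate}
Hence $R^*(F)\le2k$, while $R(F)>m$ and $Q(F)>m$.
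\end{thm}

Take a system with $|W|\ge k^2$ and subgroup $H$. Let $q=64|W|$, which is a power of $2$, and identify each of $G_1,\dots,G_4$ with $\bb F_q$ as a set. With $X$ and $\pi$ as in Section \ref{sec:lift}, the \df{function of the system} is
\[ F(x_1,\dots,x_k)=1_H\big(\pi_1(x),\pi_2(x),\pi_3(x),\pi_4(x)\big). \]
It is defined on all of $X^k$.

\begin{prop}\label{prop:lower}
If an unassisted protocol for the function of a system has cost $t$ and advantage $\epsilon$, then $\epsilon\le24\cdot4^t\,2^{-c\rho/2^k}$, where $c$ is the constant of Theorem \ref{thm:corr}.
\end{prop}
\begin{proof}
Define $\Phi$ on $\bb F_q^k$, depending only on the first four coordinates, by
\[ \Phi=|W|^2\,1_{\widetilde H}\sum_{d\in\{1,3,\dots,63\}}\theta^d. \]
Thus $\Phi=\pm32|W|^2$ where $\theta=\pm1$, and $\Phi=0$ elsewhere. The subgroup $\theta^{-1}(\{\pm1\})$ has index $32|W|^2$ in $G_1\times\dots\times G_4$ and projects onto each $G_i$. So the average of $|\Phi|$ is $1$ whenever one coordinate is fixed.

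Let $\phi_i$ be bounded functions on $G_i$, and put $f_{i,d}(u)=\E_{z\in\mu}z^d\phi_i(zU_u)$. Then
\[ \E\,\Phi\prod_{i=1}^4\phi_i=\sum_d\E_s\,T(s)^d\prod_{i=1}^4f_{i,d}(L_is), \]
which has modulus at most $2^{6-c\rho}$ by Theorem \ref{thm:corr}. Bounded functions of the remaining coordinates only multiply this by their means. Also $2^\rho\le|S|\le q^2$. By Theorem \ref{thm:lift}, every cylinder product $\phi$ satisfies
\[ |\E\,(\Phi\circ\pi)\phi|\le4\big(2^{7-c\rho}\big)^{1/2^k}\le8\cdot2^{-c\rho/2^k}. \]

Let $A(x)$ be the acceptance probability of the protocol. We have $F=1$ where $\Phi\circ\pi>0$ and $F=0$ where $\Phi\circ\pi<0$. Hence $(2A-1)(\Phi\circ\pi)\ge2\epsilon|\Phi\circ\pi|$ everywhere. Averaging, and using $\E|\Phi\circ\pi|\ge\frac12$ and Proposition \ref{prop:cyl}, we obtain $\epsilon\le(2\cdot4^t+1)\cdot8\cdot2^{-c\rho/2^k}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
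Let $n=\lceil8000\cdot2^km/c\rceil$ and take the system of Theorem \ref{thm:defect}. Then $c\rho/2^k\ge5m$. In particular $|W|\ge2^{\rho/2}\ge k^2$, so the function $F$ of the system is defined. Each of its inputs has
\[ N=r\log q\le(4k+4)2^k(50n+6)\le C\,5^km \]
bits, for an absolute constant $C$.

Player $i$ can compute $\pi_i(x)$, so (1) follows from Proposition \ref{prop:perfect}. By Proposition \ref{prop:lower}, an unassisted protocol of cost at most $m$ has advantage at most $24\cdot2^{-3m}\le2^{-m}$. This proves (2). The final assertion follows because $2^{-m}<\frac16$.
\end{proof}

\begin{remark}
For fixed $k$, Propositions \ref{prop:upper} and \ref{prop:lower} show that both $R$ and $Q$ of the function of a system are $\Theta(\rho)$, up to an additive constant. So the relations determine the unassisted cost, while the entangled cost is always bounded.
\end{remark}

The matrices of Lemma \ref{lem:matrices} were chosen at random. The rest of the construction is explicit.

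\begin{prob}
Give a deterministic polynomial time construction of systems with $\rho=\Omega(\log|W|)$.
\end{prob}

Our method needs four players. By \cite[Theorem 2.8]{BH}, a three-player XOR game with a perfect entangled strategy has classical bias bounded below by an absolute constant, so a different idea seems necessary for the following.

\begin{prob}
For three players, is $R(F)$ bounded by a function of $R^*(F)$?
\end{prob}

\end{document}
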